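\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Sclass}{\mathscr{S}}

\title{A simple micro-supported locally compact group with property~(T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The standard examples of compactly generated, simple, totally disconnected locally compact groups with a nontrivial centralizer lattice are built from trees or walls, which prevents them from having property~(T). We construct such a group that does have property~(T). It acts properly and cocompactly on a two-dimensional CAT($-1$) complex, and its elements of small support are obtained by polynomial interpolation.
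\end{abstract}

\maketitle

\section{Introduction}

Let $\Sclass$ be the class of totally disconnected locally compact groups that are compactly generated, topologically simple and not discrete. An action on a topological space is \emph{micro-supported} if for every nonempty open set $O$ some group element acts nontrivially on $O$ and trivially outside $O$. Caprace, Reid and Willis \cite{CRW} showed that $G\in\Sclass$ has a continuous micro-supported action on a profinite space with more than one point exactly if its \emph{centralizer lattice} is nontrivial. This means that $G$ contains two commuting nontrivial compact subgroups with open normalizers. The structure theory of $\Sclass$ is most advanced for these groups. For example, they are never amenable.

There are many such groups. They arise as automorphism groups of trees \cite{Ti,BM,Sm}, of polyhedral complexes with walls \cite{HP}, of right-angled buildings \cite{C} and of CAT(0) cube complexes \cite{La}. Further examples are Neretin's groups \cite{Ka} and their relatives, for which Garrido and Reid \cite{GR} have developed a general framework. In the standard examples one produces an element of small support by cutting along an edge or a wall and moving only one side. The same cuts yield an unbounded isometric action on a Hilbert space, so that Kazhdan's property~(T) fails \cite{NR,Na}.

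The classical Kazhdan groups in $\Sclass$ have a different origin. They are simple algebraic groups of higher rank over local fields, whose centralizer lattice is trivial, and certain complete Kac--Moody groups \cite{DJ}. To our knowledge, it has been open whether a group in $\Sclass$ with nontrivial centralizer lattice can have property~(T). We show that it can.

\begin{theorem}\label{thm:main}
For every prime $p>10^4$ there is a group $G\in\Sclass$, with a compact open pro-$p$ subgroup, such that
\begin{enumerate}
\item[(i)] $G$ acts continuously, properly and cocompactly on a locally finite two-dimensional \textup{CAT($-1$)} complex $X$, and it contains a cocompact lattice;
\item[(ii)] $G$ has property~\textup{(T)};
\item[(iii)] the action of $G$ on $\partial X$ is faithful and micro-supported, and the centralizer lattice of $G$ is nontrivial;
\item[(iv)] $G$ is simple as an abstract group.
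\end{enumerate}
\end{theorem}

By \cite{NR}, every continuous action of $G$ on a CAT(0) cube complex has bounded orbits. Hence a nontrivial centralizer lattice does not in general give rise to walls.

The lattice in (i) is the fundamental group $W$ of a complex of finite groups over the cone on an expander. Hyperbolic Kazhdan groups of a similar kind were constructed in \cite{LMW,CCKW}. We prove property~(T) for $W$ by showing that its harmonic cocycles vanish. This step is a variant of the spectral criterion of Ershov and Jaikin-Zapirain \cite{EJ}, which builds on \cite{DJ}. The group $G$ consists of the automorphisms of $X$ with prescribed local action, in the spirit of Burger and Mozes \cite{BM}, and the last step of the simplicity proof is the commutator argument of Tits \cite{Ti}.

The new ingredient is the choice of the local actions. Elements of $G$ are described by polynomials that are attached to vertices of $X$ and have to take matching values along edges, much as in a Tanner code \cite{Ta}. Suppose that we choose these polynomials one at a time, moving away from a convex set. By negative curvature, each vertex inherits only a few conditions from its predecessors, and these can be met by interpolation. This takes over the role of cutting along a wall.

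\section{Preliminaries on cocycles and negative curvature}\label{sec:prelim}

Let $W$ be a finitely generated group and $\mu$ a symmetric probability measure whose support is finite and generates $W$. A \emph{cocycle} for an orthogonal representation $\pi$ is a map $c$ from $W$ to the representation space with $c(gh)=c(g)+\pi(g)c(h)$. For the inner product $\sum_s\mu(s)\langle c(s),c'(s)\rangle$, the cocycles orthogonal to all coboundaries are the \emph{harmonic} ones, those with $\sum_s\mu(s)c(s)=0$. By Shalom's theorem \cite{Sh}, see also \cite[Section~3.2]{BHV}, $W$ has property~(T) if all harmonic cocycles are zero.

For a finite subgroup $H\leq W$, let $P_H$ be the projection onto the $H$-invariant vectors and let $u_H$ be the average of $c$ over $H$. Then $c(h)=u_H-\pi(h)u_H$ for $h\in H$. Averaging this identity gives
\begin{equation}\label{eq:averages}
P_Hu_H=0\qquad\text{and}\qquad u_K=(1-P_K)u_H\quad\text{for }K\leq H.
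\end{equation}

Now let $X$ be a locally finite, piecewise hyperbolic CAT($-1$) triangle complex with finitely many shapes. We write $\bar X=X\cup\partial X$, and $\Nb_R(Z)$ for the closed $R$-neighborhood of $Z$. Balls are closed. An open subset of $\bar X$ will be called \emph{deep} if it meets $\partial X$. We use the following standard facts, see \cite{BH} for (G1)--(G3) and \cite[Section~8.2]{Gr} for (G4).

\begin{enumerate}
\item[(G1)] The angle between two geodesics at a vertex is the minimum of $\pi$ and the distance of their directions in the link. It is at most the Euclidean comparison angle. If it equals $\pi$, then the concatenation is a geodesic.
\item[(G2)] In any quadrilateral, the sum of the squares of the diagonals is at most the sum of the squares of the sides. If $c$ is the point of a closed convex set $C$ that is nearest to $v$, then $d(v,c')^2\geq d(v,c)^2+d(c,c')^2$ for all $c'\in C$.
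\item[(G3)] If $Z$ is closed and quasiconvex, then there is a constant $D_Z$ such that any nearest points $c,c'\in Z$ of any $v,v'\in X$ satisfy $d(c,c')\leq d(v,v')+D_Z$. A union of geodesics issuing from one point is quasiconvex.
\item[(G4)] Suppose that $W$ acts properly and cocompactly on $X$ and that $|\partial X|\geq3$. Then $\partial X$ has no isolated points, and for all deep sets $O,O'$ there is $w\in W$ with $w(\bar X\setminus O)\subset O'$. Equivalently, $w^{-1}(\bar X\setminus O')\subset O$.
\end{enumerate}

\section{The setting for the groups $W$ and $G$}\label{sec:setting}

Fix $k=18$ and a prime $p>10^4$, and let $\F=\F_p$. The vectors $\xi_r=(r,1)\in\F^2$, $1\leq r\leq k$, are pairwise non-proportional. Let $S_d$ be the space of homogeneous polynomials of degree $d$ on $\F^2$, and let $\ev^d_\xi\in S_d^*$ be the evaluation at $\xi$. The values of a polynomial in $S_d$ can be prescribed freely at any $d+1$ pairwise non-proportional vectors, and they determine it. We let $g\in\SL_2(\F)$ act on $S_d^*$ by $(g\lambda)(h)=\lambda(h\circ g)$, so that $g\,\ev^d_\xi=\ev^d_{g\xi}$.

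We need the three finite groups
\[
K=\F^3,\qquad A=\F^2\times\F^2,\qquad B=V\rtimes\SL_2(\F),\quad\text{where }V=S_{k+1}^*\oplus S_1^*.
\]
The image of $b\in B$ in $\SL_2(\F)$ is denoted $\bar b$. The stabilizer $U_r$ of $\xi_r$ in $\SL_2(\F)$ consists of the transvections $g_r(z)\colon\eta\mapsto\eta+z\det(\xi_r,\eta)\xi_r$, $z\in\F$. For $1\leq r\leq k$ we define injective homomorphisms $\iota_r\colon K\to A$ and $\kappa_r\colon K\to B$ by
\begin{align*}
\iota_r(x,y,z)&=\big(x\xi_r,\;y\xi_r+(z,0)\big),\\
\kappa_r(x,y,z)&=\big((x\,\ev^{k+1}_{\xi_r},\;y\,\ev^1_{\xi_r}),\;g_r(z)\big).
\end{align*}
For $r\neq s$ we have $\kappa_r(K)\cap\kappa_s(K)=1$, because $U_r\cap U_s=1$ and the evaluations at $\xi_r$ and $\xi_s$ are linearly independent.

\begin{lemma}\label{lem:finite}
Consider an orthogonal representation $\pi$ of $A$ or $B$ without nonzero invariant vectors. Let $P_r$ be the projection onto the vectors fixed by $\iota_r(K)$, respectively $\kappa_r(K)$. Then
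\[
\Big\|\frac1k\sum_{r=1}^kP_r\Big\|\leq\varepsilon:=0.097.
\]
In particular, each of $A$ and $B$ is generated by its $k$ copies of $K$.
\end{lemma}
\begin{proof}
We may complexify $\pi$. Since $\iota_r(K)=\F\xi_r\times\F^2$, a nontrivial character of $A$ is trivial on at most one of these subgroups. This gives the bound $1/k$ for $A$.

For $B$ we claim that $\|P_sv\|^2\leq\frac{k+1}p\|v\|^2$ whenever $P_rv=v$ and $r\neq s$. The space of $V$-invariant vectors and its orthogonal complement are subrepresentations, so we can treat them separately.

Suppose first that there are no nonzero $V$-invariant vectors. The characters of $V$ correspond to pairs $(h,\ell)\in S_{k+1}\oplus S_1$. The spectral measure of $v$ is $U_r$-invariant and gives no mass to $(0,0)$, and $\|P_sv\|^2$ is at most the mass of the pairs that vanish at $\xi_s$. The $p$ vectors $g_r(z)\xi_s$ are pairwise non-proportional, so a nonzero pair vanishes at no more than $k+1$ of them. Averaging over $U_r$ proves the claim in this case.

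Suppose next that $V$ acts trivially. For $\eta\in\F^2\setminus\{0\}$ put $v_\eta=\pi(g)v$, where $g\xi_r=\eta$, and let $\chi(\eta)=\langle v_\eta,v\rangle$. The vector $\sum_\eta v_\eta$ is invariant, so $\sum_\eta\chi(\eta)=0$. Moreover,
\[
\sum_{t\neq0}\chi(t\xi_r)=\frac1{p-1}\Big\|\sum_{t\neq0}v_{t\xi_r}\Big\|^2\geq0.
\]
The function $\chi$ is $U_r$-invariant. The $U_r$-orbits outside $\F\xi_r$ are the nonzero level sets of $\det(\xi_r,\cdot)$. Each has $p$ elements and contains exactly one of the vectors $g_s(z)\xi_r$, $z\neq0$. Therefore
\[
p\,\|P_sv\|^2=\sum_z\chi\big(g_s(z)\xi_r\big)=\|v\|^2+\frac1p\sum_{\eta\notin\F\xi_r}\chi(\eta)\leq\|v\|^2,
\]
and the claim holds again.

Thus $\|P_rP_s\|\leq\sqrt{19/p}<0.0436$ for $r\neq s$. The operator $\sum_rP_r$ has the same norm as the block matrix $(P_rP_s)_{r,s}$, which is at most $1+17\cdot0.0436<18\,\varepsilon$. For the last statement, apply the bound to the functions of mean zero on the cosets of the subgroup generated by the copies of $K$.
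\end{proof}

By \cite{LPS} there are connected bipartite $18$-regular Ramanujan graphs of arbitrarily large girth. Fix such a graph $\Theta$ of girth at least $28$, with vertex classes $I$ and $J$. The second largest eigenvalue of its normalized adjacency matrix is at most $2\sqrt{17}/18<1/2$. At each vertex we number the incident edges from $1$ to $k$.

Take a copy $A_i$ of $A$ for each $i\in I$ and a copy $B_j$ of $B$ for each $j\in J$. Let $W$ be the quotient of their free product by the following relations: if the edge $e=ij$ has number $r$ at $i$ and number $s$ at $j$, then $\iota_r(t)\in A_i$ equals $\kappa_s(t)\in B_j$ for all $t\in K$. We write $K_e$ for this common subgroup and put $\xi_e=\xi_s$.

These data form a simple complex of groups over the cone $Y$ on $\Theta$, with the trivial group on every simplex that contains the apex. We make each triangle of $Y$ hyperbolic, with angle $\pi/7$ at the apex, $\pi/2$ at its vertex in $I$ and $\pi/3$ at its vertex in $J$. The vertex links of the local developments are as follows.
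\begin{itemize}
\item At the apex, the link is $\Theta$ with edges of length $\pi/7$.
\item At $i\in I$, it is the incidence graph between the elements of $A$ and the cosets of the subgroups $\iota_r(K)$, with edges of length $\pi/2$. Its girth is at least $4$.
\item At $j\in J$, it is the corresponding graph for $B$, with edges of length $\pi/3$. Its girth is at least $6$, as the $\kappa_r(K)$ intersect trivially.
\end{itemize}
No link has an injective loop shorter than $2\pi$. A simple complex of groups over a simply connected complex whose local developments have curvature $\leq-1$ is strictly developable, with CAT($-1$) development \cite[Theorem~II.12.28]{BH}. Hence $A_i$ and $B_j$ embed in $W$, and $W$ acts properly on a locally finite CAT($-1$) complex $X$ with strict fundamental domain $Y$.

The vertices of $X$ are the \emph{apices} $w\in W$, the \emph{$A$-vertices} $wA_i$ and the \emph{$B$-vertices} $wB_j$. The edges between $A$- and $B$-vertices correspond to the cosets $wK_e$, and we call them \emph{rim edges}. Let $o$ be the apex $1\in W$, let $\rho$ be the diameter of $Y$, and let $L$ be twice the length of a rim edge. The description of the links and (G1) give:
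\begin{enumerate}
\item[(R1)] Two distinct rim edges at an $A$-vertex form a geodesic, of length $L$.
\item[(R2)] If two distinct rim edges at a $B$-vertex have distance less than $4\pi/3$ in the link, then they are $wK_e$ and $wK_{e'}$ for one $w\in W$ and edges $e\neq e'$ of $\Theta$.
\end{enumerate}
Every edge lies in at least two triangles, so all geodesics extend to lines \cite[Proposition~II.5.10]{BH}. Extending three rim edges at an $A$-vertex shows $|\partial X|\geq3$. An isometry that is trivial on $\partial X$ preserves every line and, as it fixes a third boundary point, fixes the line pointwise. Hence the isometry group of $X$ acts faithfully on $\partial X$.

We turn to the local actions. For $\sigma\in\F$ and $f\in S_k$ define automorphisms of $K$, $A$ and $V$ by
\[
\tau_\sigma(x,y,z)=(x,y+\sigma x,z),\qquad
\alpha_\sigma(\eta,\zeta)=(\eta,\zeta+\sigma\eta),\qquad
T_f(\lambda,\nu)=(\lambda,\nu+\lambda_f),
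\]
where $\lambda_f(\ell)=\lambda(f\ell)$ for $\ell\in S_1$. Let $\beta_f$ be the permutation $(n,g)\mapsto(T_fn,g)$ of $B$. It is not a homomorphism in general. We have $\alpha_\sigma\alpha_{\sigma'}=\alpha_{\sigma+\sigma'}$ and $\beta_f\beta_{f'}=\beta_{f+f'}$, and both kinds of maps determine their parameter. From $T_fg=gT_{f\circ g}$ and $(\ev^{k+1}_\xi)_f=f(\xi)\ev^1_\xi$ we get
\begin{gather}
\beta_f(bb')=\beta_f(b)\,\beta_{f\circ\bar b}(b'),\label{eq:twisted}\\
\alpha_\sigma\circ\iota_r=\iota_r\circ\tau_\sigma,\qquad
\beta_f\circ\kappa_r=\kappa_r\circ\tau_{f(\xi_r)}.\label{eq:restrict}
\end{gather}

Let $G$ be the set of permutations $\varphi$ of $W$ for which there are $\sigma(w,i)\in\F$ and $f(w,j)\in S_k$ such that
\begin{equation}\label{eq:local}
\varphi(wa)=\varphi(w)\,\alpha_{\sigma(w,i)}(a),\qquad
\varphi(wb)=\varphi(w)\,\beta_{f(w,j)}(b)
\end{equation}
for all $w\in W$, $a\in A_i$ and $b\in B_j$. This is a closed subgroup of $\mathrm{Sym}(W)$ for the topology of pointwise convergence. It permutes the cosets of each of the groups $A_i$, $B_j$ and $K_e$, so it acts faithfully and isometrically on $X$.

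The stabilizer $G_o$ is compact and open. It is pro-$p$: if $\varphi$ fixes $w$, then $\varphi^p$ fixes all $wA_i$ and $wB_j$ pointwise, so by induction the image of $G_o$ in the permutation group of any word metric ball around $1$ is a $p$-group. The left translations form a copy of $W$ in $G$ with $G=WG_o$ and $W\cap G_o=1$. Thus $G$ is totally disconnected, locally compact and compactly generated, and $W$ is a cocompact lattice. This gives part~(i) of Theorem~\ref{thm:main}.

To describe $G_o$, we attach to each $B$-vertex $v=w_0B_j$ the vector space
\[
S(v)=\{f\colon w_0B_j\to S_k\mid f(wb)=f(w)\circ\bar b\ \text{ for all }w\in w_0B_j,\ b\in B_j\}.
\]
The \emph{value} of $f\in S(v)$ on a rim edge $wK_e$ at $v$ is $f(w)(\xi_e)\in\F$. This is well defined because $\bar t\xi_e=\xi_e$ for $t\in K_e$. Under the isomorphism $S(v)\cong S_k$, $f\mapsto f(w_0)$, the value on $w_0bK_e$ becomes the evaluation at $\bar b\xi_e$.

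A family of elements $f_v\in S(v)$, indexed by some set of $B$-vertices, is \emph{compatible} if $f_v$ and $f_{v'}$ have the same value on $[v,a]$ and $[v',a]$ whenever $v$ and $v'$ are adjacent to a common $A$-vertex $a$. A compatible family on all $B$-vertices is a \emph{field}. By \eqref{eq:twisted}, \eqref{eq:restrict} and \eqref{eq:local}, the polynomials $f(w,j)$ of any $\varphi\in G$ form a field, and
\begin{equation}\label{eq:sigma}
\sigma(w,i)=f(w,j)(\xi_e)\qquad\text{for every edge }e=ij.
\end{equation}

\begin{lemma}\label{lem:fields}
\textup{(a)} Every field is the field of an element of $G_o$.

\textup{(b)} Let $Z\subset X$ be connected and contain an apex at which $\varphi,\psi\in G$ agree. If the fields of $\varphi$ and $\psi$ agree on $\Nb_\rho(Z)$, then $\varphi=\psi$ on $Z$.
\end{lemma}
\begin{proof}
(a) Given a field, define $\sigma(w,i)$ by \eqref{eq:sigma}. By compatibility it depends only on the coset $wA_i$. In view of \eqref{eq:twisted}, the formulas
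\[
(w,w')\cdot a=\big(wa,\,w'\alpha_{\sigma(w,i)}(a)\big),\qquad
(w,w')\cdot b=\big(wb,\,w'\beta_{f(w,j)}(b)\big)
\]
define right actions of $A_i$ and $B_j$ on $W\times W$. By \eqref{eq:restrict} they agree on the groups $K_e$, so they combine to an action of $W$. Define $\varphi$ by $(1,1)\cdot w=(w,\varphi(w))$. Then $\varphi(1)=1$ and \eqref{eq:local} holds. In particular, $\varphi$ maps each coset of $A_i$, $B_j$ or $K_e$ bijectively to a coset of the same group. It therefore induces a simplicial map $X\to X$ that is an isomorphism on all vertex links. This is a covering map, and it is bijective because $X$ is simply connected.

(b) Suppose that the cone $wY$ meets $Z$ and that $\varphi(w)=\psi(w)$. Then $\varphi=\psi$ on $wY$. All $B$-vertices of $wY$ lie in $\Nb_\rho(Z)$, so \eqref{eq:local} and \eqref{eq:sigma} show that $\varphi$ and $\psi$ agree on all $wA_i$ and $wB_j$, that is, at the apex of every cone that meets $wY$. The statement follows since $Z$ is connected.
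\end{proof}

\section{Proof of the main result}

We begin with property~(T), where only the lattice is involved.

\begin{lemma}\label{lem:T}
The groups $W$ and $G$ have property~\textup{(T)}.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:finite} the groups $K_e$ generate $W$. Let $\mu$ be the average of the uniform measures on the $K_e$, and let $c$ be a harmonic cocycle. For an edge $e$ or a vertex $\theta$ of $\Theta$, let $u_e$ or $u_\theta$ be the average of $c$ over the associated finite group. Harmonicity says that $\sum_eu_e=0$.

If $\theta\in e$, then \eqref{eq:averages} shows that $u_\theta=u_e+P_{K_e}u_\theta$ is an orthogonal decomposition, and that Lemma~\ref{lem:finite} applies to $u_\theta$. Hence $\frac1k\sum_{e\ni\theta}\|u_\theta-u_e\|^2\leq\varepsilon\|u_\theta\|^2$ and $\frac1k\sum_{e\ni\theta}\|u_e\|^2\geq(1-\varepsilon)\|u_\theta\|^2$, so that
\begin{equation}\label{eq:star}
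\sum_{e\ni\theta}\|u_\theta-u_e\|^2\leq\delta^2\sum_{e\ni\theta}\|u_e\|^2,
\qquad\text{where }\delta^2=\frac\varepsilon{1-\varepsilon}<\frac19.
\end{equation}

Let $e=(\theta,\theta')$ be a uniformly random oriented edge, and write $\|\cdot\|_2$ for the $L^2$-norm of a random vector. By \eqref{eq:star}, both $\|u_\theta-u_e\|_2$ and $\|u_{\theta'}-u_e\|_2$ are at most $\delta\|u_e\|_2$. Let $m$ be the mean of $u_\theta$. The eigenvalue bound for $\Theta$ gives
\[
\|u_\theta-m\|_2\leq\|u_\theta-u_{\theta'}\|_2\leq2\delta\|u_e\|_2.
\]
As $u_e$ has mean zero, we obtain
\[
\|u_e\|_2\leq\|u_e-m\|_2\leq\|u_e-u_\theta\|_2+\|u_\theta-m\|_2\leq3\delta\|u_e\|_2.
\]
Since $3\delta<1$, all $u_e$ vanish. So $c$ vanishes on every $K_e$, and $c=0$. Thus $W$ has property~(T), and so does every locally compact group that contains $W$ as a lattice \cite[Theorem~1.7.1]{BHV}.
\end{proof}

So far we have not seen a single element of $G\setminus W$. All the elements that we need will come from the next lemma.

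\begin{lemma}\label{lem:extension}
Let $Z\subset X$ be nonempty, closed and quasiconvex. There is $R_0\geq0$, with $R_0=0$ if $Z$ is convex, such that the following holds for all $R\geq R_0$.
\begin{enumerate}
\item[(a)] Every compatible family on the $B$-vertices of $\Nb_R(Z)$ extends to a field.
\item[(b)] For every $B$-vertex $v_0\notin\Nb_R(Z)$ there is a field that is zero on $\Nb_R(Z)$ and nonzero at $v_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Z$ is not convex, put $R_0=2(L+D_Z)$. Let $v$ be a $B$-vertex with $d(v,Z)>R_0$, and let $c\in Z$ be nearest to $v$. Call a rim edge $[v,a]$ \emph{inward} if $a$ is adjacent to a $B$-vertex $v'\neq v$ with $d(v',Z)\leq d(v,Z)$. We claim that every inward edge satisfies
\begin{equation}\label{eq:angle}
\angle_v(a,c)<2\pi/3.
\end{equation}
By (R1), $\angle_v(a,c)=\angle_v(v',c)$ and $d(v,v')=L$. Let $c'\in Z$ be nearest to $v'$. If $Z$ is convex, then (G2) gives
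\begin{align*}
d(v',c)^2&\leq d(v,v')^2+d(v',c')^2+d(c',c)^2+d(c,v)^2-d(v,c')^2\\
&\leq d(v,v')^2+d(v,c)^2,
\end{align*}
so the angle is at most $\pi/2$. Otherwise, we use $d(v',c')\leq d(v,c)\leq d(v,c')$, which implies $\angle_v(v',c')\leq\pi/2$. By (G3) we have $d(c,c')<d(v,c)/2$, whence $\angle_v(c',c)<\pi/6$. This proves \eqref{eq:angle} in both cases.

Any two inward edges at $v$ therefore have distance less than $4\pi/3$ in the link. By (R2) they belong to different edges of $\Theta$, so there are at most $k$ of them. Also by (R2), the isomorphism $S(v)\cong S_k$ turns their values into evaluations at pairwise non-proportional vectors. Since $\dim S_k=k+1$, we conclude:
\begin{enumerate}
\item[($*$)] The values of an element of $S(v)$ on the inward edges can be prescribed arbitrarily, and some nonzero element of $S(v)$ has value zero on all of them.
\end{enumerate}

The spaces $S(v)$ are finite, so by compactness it suffices to extend the given family to an arbitrary finite set of further $B$-vertices. We add these vertices in order of nondecreasing distance from $Z$. When $v$ is added, compatibility prescribes a value on $[v,a]$ only if $a$ is adjacent to a $B$-vertex that has already been treated. In that case $[v,a]$ is inward, and the prescribed value is unambiguous because the family is compatible so far. So $f_v$ can be chosen by ($*$), and (a) follows.

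For (b), start with the zero family and consider finite sets containing $v_0$. Choose $f_v=0$ for the vertices that precede $v_0$, choose $f_{v_0}\neq0$ by ($*$), and continue as before. The condition $f_{v_0}\neq0$ persists in the limit.
\end{proof}

\begin{remark}
A nonzero polynomial in $S_k$ vanishes on at most $k$ of the $p+1$ lines in $\F^2$. Hence a field that is nonzero at $v$ has a nonzero value on almost all rim edges at $v$, and it is far from being concentrated along a wall. The lemma works because the few zeros that are available can be placed on the inward edges.
\end{remark}

For a closed set $\Lambda\subset\partial X$, let $Z(\Lambda)$ be the union of the rays from $o$ to $\Lambda$. It is closed, connected and quasiconvex, and its closure in $\bar X$ is $Z(\Lambda)\cup\Lambda$. If $\Lambda$ has nonempty interior, then this closure contains a deep set, because geodesics from $o$ extend to rays.

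\begin{lemma}\label{lem:micro}
For every nonempty open set $O\subset\partial X$ and every $r>0$, some nontrivial element of $G$ fixes $\partial X\setminus O$ and $\Ball(o,r)$ pointwise. In particular, $G$ is not discrete and its action on $\partial X$ is micro-supported. Moreover, $G$ has two commuting infinite compact subgroups with open normalizers.
\end{lemma}
\begin{proof}
Let $Z=Z(\partial X\setminus O)\cup\Ball(o,r)$ and $R\geq\max(R_0,\rho)$. A ray ending in $O$ leaves every bounded neighborhood of $Z$, so there are $B$-vertices outside $\Nb_R(Z)$. Lemma~\ref{lem:extension}(b) provides a nonzero field that vanishes on $\Nb_R(Z)$. By Lemma~\ref{lem:fields} it belongs to a nontrivial element of $G_o$ that fixes $Z$, and hence $\partial X\setminus O$. Recall that a nontrivial isometry of $X$ acts nontrivially on $\partial X$.

For the last statement, choose nonempty open sets $O_1,O_2\subset\partial X$ with disjoint closures, and let $U$ be the pointwise stabilizer of $\Ball(o,r)$. For $\varphi\in U$ and $\omega\in\partial X$, the rays from $o$ to $\omega$ and to $\varphi\omega$ coincide up to time $r$. So $UO_1$ and $UO_2$ are disjoint if $r$ is large. For $m=1,2$, the elements of $U$ that fix $\partial X\setminus UO_m$ form a closed normal subgroup of $U$. These two subgroups commute, and they are infinite by the first part.
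\end{proof}

It remains to prove simplicity. Let $G^+$ be the normal subgroup of $G$ generated by the elements that fix some deep subset of $\bar X$ pointwise.

\begin{lemma}\label{lem:generation}
We have $G^+=G$.
\end{lemma}
\begin{proof}
\emph{Step 1: $G^+$ is open.} Choose disjoint closed sets $\Lambda_1,\Lambda_2\subset\partial X$ with nonempty interior, and put $Z_m=Z(\Lambda_m)$. Let $R\geq\rho$ be large enough for Lemma~\ref{lem:extension} to apply to $Z_1\cup Z_2$. The set $\Omega=\Nb_{R+L}(Z_1)\cap\Nb_{R+L}(Z_2)$ is bounded, since it has no accumulation point in $\partial X$. So there is $r_0$ such that the field of any $\varphi$ fixing $\Ball(o,r_0)$ pointwise vanishes on $\Omega$.

For such a $\varphi$, take its field on $\Nb_R(Z_1)$ and the zero family on $\Nb_R(Z_2)$. Together they form a well-defined compatible family, by (R1) and the choice of $\Omega$. Extend it to a field, and let $\psi\in G_o$ be the associated element. By Lemma~\ref{lem:fields}(b), $\psi$ fixes $Z_2$ and $\psi^{-1}\varphi$ fixes $Z_1$. Hence $\varphi\in G^+$. As $G^+$ is normal, it contains the pointwise stabilizer of $\Ball(w,r_0)$ for every $w\in W$.

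\emph{Step 2: $G^+$ contains $G_o$.} Since $\Theta$ has girth at least $28$, there are $j_1,j_2\in J$ at combinatorial distance $14$. The edges from $o$ to $B_{j_1}$ and $B_{j_2}$ have distance $2\pi$ in the link of $o$. Extend them to geodesic edge paths that alternate between apices and $B$-vertices. This is possible by (G1): at an apex we use the girth of $\Theta$, and at a $B$-vertex we use that $B$ is not the union of the $\kappa_r(K)$. On the $m$-th path choose an apex $w_m$ with $d(o,w_m)\geq r_0+\rho$, and let $C_m=\Ball(w_m,d(o,w_m))$.

Every $x\in C_m\setminus\{o\}$ satisfies $\angle_o(x,w_m)\leq\pi/2$. So by (G1) all geodesics from $C_1$ to $C_2$ pass through $o$. It follows that $C_1\cup C_2$ is convex and that $C_1\cap C_2=\{o\}$. By (R1) it also follows that no $B$-vertex of $C_1$ has an adjacent $A$-vertex in common with a $B$-vertex of $C_2$.

Now let $\varphi\in G_o$ be arbitrary. Its field on $C_1$ and the zero family on $C_2$ are compatible, so they extend to the field of some $\psi\in G_o$. Applying \eqref{eq:local} along the two paths gives $\psi(w_1)=\varphi(w_1)$ and $\psi(w_2)=w_2$. By Lemma~\ref{lem:fields}(b), $\psi$ fixes $\Ball(w_2,r_0)$ and $\psi^{-1}\varphi$ fixes $\Ball(w_1,r_0)$. Step~1 shows that $\varphi\in G^+$.

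\emph{Step 3: $G^+$ contains $W$.} Fix $i\in I$. Lemma~\ref{lem:extension}(a), applied to a single $B$-vertex adjacent to $A_i$, yields $\varphi\in G_o$ with $\sigma(1,i)=1$. For $a\in A_i$ we have $\varphi(a)=\alpha_1(a)$, so the element $\alpha_1(a)^{-1}\varphi a$ of $G$ fixes $o$. By Step~2, $a$ and $\alpha_1(a)$ have the same image in $G/G^+$. Hence $G^+$ contains the subgroup $0\times\F^2$ of $A_i$, and with it the elements $(0,0,z)$ of $K_e$ for all $e\ni i$.

Inside $B_j$ these elements form one of the subgroups $U_s$. The normal closure of $U_s$ in $B$ contains $\SL_2(\F)$. It also contains $V$, because $k+1$ is odd and so $-1\in\SL_2(\F)$ acts on $V$ as $-1$. Thus $G^+$ contains every $B_j$. These groups contain all $K_e$ and hence generate $W$. Since $G=WG_o$, the lemma follows.
\end{proof}

To finish the proof of Theorem~\ref{thm:main}, let $H$ be a normal subgroup of $G$, not necessarily closed, with a nontrivial element $n$. Since $n$ moves a boundary point, there is a deep set $O$ with $nO\cap O=\emptyset$. By (G4) we can choose pairwise disjoint deep sets $O_1,O_2,O_3\subset O$ and $w\in W$ with $w(\bar X\setminus O_1)\subset O_2$. The element $t=wnw^{-1}n$ lies in $H$ and satisfies
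\[
tO\subset wnw^{-1}(\bar X\setminus O_2)\subset wnO_1\subset w(\bar X\setminus O_1)\subset O_2.
\]
Consequently the sets $t^mO_3$, $m\geq0$, are pairwise disjoint.

Let $g\in G$ fix a deep set pointwise. To show that $g\in H$ we may conjugate $g$, so by (G4) we may assume that it fixes $\bar X\setminus O_3$. The permutations $t^mgt^{-m}$ of $W$, $m\geq0$, then have disjoint supports. Their product converges to a permutation $h$, which lies in the closed group $G$. We have $h=g\cdot tht^{-1}$, and hence
\[
g=(hth^{-1})\,t^{-1}\in H.
\]
By Lemma~\ref{lem:generation}, $H=G$. This proves~(iv), and since $G$ is not discrete, $G\in\Sclass$. Parts~(ii) and~(iii) are Lemmas~\ref{lem:T} and~\ref{lem:micro}. \qed

\begin{remark}
Apart from being its edge group, $K$ serves to identify two differently behaved subgroups. Its third coordinate lies in the part of $A$ that is swept out by the shears $\alpha_\sigma$, and it normally generates $B$. Step~3 uses exactly this to rule out discrete quotients of $G$.
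\end{remark}

A group in $\Sclass$ is \emph{locally decomposable} if some compact open subgroup is a direct product of two infinite closed subgroups \cite{CRW}. This is stronger than having a nontrivial centralizer lattice, and it is the setting of \cite{GR}. Our proof does not produce such a decomposition.

\begin{question}
Can a locally decomposable group in $\Sclass$ have property~(T)?
\end{question}

\end{document}
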